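\documentclass[a4paper]{amsart}
\usepackage{amssymb,a4wide,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\uE}{\underline{E}}
\newcommand{\ti}{\widetilde}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title{The Exact Range of the Macroscopic Band Width Inequality}
\author{Claude}
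\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed manifolds $M^{n-1}$ for which small unit balls in the universal cover of a Riemannian band $(M\times[0,1],g)$ force the band to be narrow. They are exactly the manifolds whose fundamental class survives in the classifying space for proper actions of $\pi_1(M)$. They include all essential manifolds with torsion-free fundamental group. For these $M$, if all unit balls in the universal cover have volume at most $v\leq\e_n=\frac1{96}(2400n)^{-n}$, then the width is less than $v/\e_n$. Over every other $M$ there are arbitrarily wide bands with arbitrarily small unit balls. The main step is an equivariant version of Guth's theorem on Urysohn width, proved by means of a volume decreasing flow in Hilbert space.
\end{abstract}

\keywords{Band width inequality, macroscopic scalar curvature, Urysohn width, essential manifolds, proper actions}
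\subjclass[2020]{53C23}

\maketitle

\section{Introduction}

In this paper closed manifolds are smooth and connected, Riemannian metrics are smooth, and balls are open.

\begin{definition}
A \emph{Riemannian band} over a closed manifold $M^{n-1}$ is the product $V=M\times[0,1]$ together with a Riemannian metric $g$. The distance between its two boundary components is written $\wid(V,g)$.
\end{definition}

Gromov \cite{Gro18} showed that a positive lower bound on the scalar curvature limits the width of a band over a torus. He conjectured the same for every $M$ of dimension at least five that carries no metric of positive scalar curvature. Zeidler \cite{Zei22} and Cecchini \cite{Cec20} obtained such bounds for spin manifolds with non-zero Rosenberg index.

R\"ade found a counterpart in which the curvature bound is replaced by a bound on volumes of balls. He calls a closed orientable manifold \emph{filling enlargeable} if it has Riemannian coverings of arbitrarily large filling radius.

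\begin{theorem}[{\cite[Theorem 1.6]{Rad19}}]\label{thm:raede}
A Riemannian band over a filling enlargeable manifold $M^{n-1}$ has width at most $1$, provided that the volumes of the unit balls in its universal cover lie below a positive constant depending only on $n$.
\end{theorem}

We find the exact class of manifolds $M$ for which this statement is true, and we show that the width is then bounded linearly by the volume.

\subsection{Macroscopic scalar curvature}

Positive scalar curvature makes very small balls smaller than Euclidean ones. An upper bound for the volumes of the $R$-balls in the universal cover is therefore regarded as a lower bound for scalar curvature at scale $R$. Gromov \cite{Gro86} conjectured that the universal cover of a closed aspherical $n$-manifold always contains an $R$-ball of at least the Euclidean volume $\omega_nR^n$. Guth \cite{Gut11} proved this with a smaller constant. The sharp statement for the two-dimensional torus is a recent theorem of Chodosh and Vikman \cite{CV26}.

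Theorem \ref{thm:raede} is obtained by doubling the band and applying Guth's estimate for the Urysohn width \cite{Gut17}, in the form given by Papasoglu \cite{Pap20}, to a large covering of the double. The best constant we know of in that estimate is Nabutovsky's $2/n!$ \cite{Nab22}.

The closest later result is due to Braun and Sauer \cite[Theorem 1.3]{BS21}, who extended Guth's lower bound for volumes of balls to all rationally essential manifolds. Combined with R\"ade's doubling, it gives Theorem \ref{thm:raede} for rationally essential $M$. This class contains the filling enlargeable manifolds \cite[Remark 4.8]{Rad19}. The corresponding obstruction for scalar curvature itself was announced in \cite{OAI26}.

These results do not treat fundamental classes of finite order, and here both kinds of behaviour occur. The inequality fails for the essential manifold $\R P^{n-1}$ \cite[Example 3.3]{Rad19}. It holds for essential manifolds if one also assumes that the systole exceeds twice the radius of the balls \cite[Theorem 1.7]{Rad19}. R\"ade left open whether it holds for \emph{width enlargeable} manifolds, that is, for those with coverings of arbitrarily large Urysohn width in codimension one \cite[Remarks 2.28 and 3.2]{Rad19}.

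\subsection{Main results}

Let $M^m$ be a closed manifold with fundamental group $\Gamma$. Let $\cO$ be the $\Gamma$-module $\Z$ twisted by the orientation character. For a $\Gamma$-CW complex $Y$ put
\[
H^\Gamma_*(Y;\cO)=H_*\big(\cO\otimes_{\Z\Gamma}C_*(Y)\big).
\]
The group $H^\Gamma_m(\ti M;\cO)\cong\Z$ is generated by the fundamental class $[M]$. We write $E\Gamma$ and $\uE\Gamma$ for the classifying spaces for free and for proper actions.

\begin{definition}
The manifold $M$ is \emph{essential} if $[M]$ has non-zero image in $H^\Gamma_m(E\Gamma;\cO)$. It is \emph{properly essential} if $[M]$ has non-zero image in $H^\Gamma_m(\uE\Gamma;\cO)$.
\end{definition}

Manifolds that are essential with coefficients $\Z$ or $\Z_2$, as in \cite{Rad19}, are essential in this sense. An orientable $M$ is properly essential exactly when $[M]$ is non-zero in the ordinary homology group $H_m(\uE\Gamma/\Gamma;\Z)$. This class has appeared before in connection with positive scalar curvature, see \cite{PS}. For $n\geq2$ we set
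\[
\delta_n=\tfrac1{16}(2400n)^{-n},\qquad \e_n=\tfrac16\delta_n .
\]

\begin{theorem}\label{thm:band}
Let $n\geq2$, let $M^{n-1}$ be a closed manifold and let $V=M\times[0,1]$.
\begin{enumerate}[(i)]
\item If $M$ is properly essential, then for every metric $g$ on $V$ and every $R>0$ there is a point $p\in\ti V$ with
\begin{equation}\label{eq:band}
\vol B_R(p)>\e_nR^{n-1}\min\{\wid(V,g),R\}.
\end{equation}
In particular, if all unit balls in $\ti V$ have volume at most $v\leq\e_n$, then $\wid(V,g)<v/\e_n$.
\item If $M$ is not properly essential, then for all $L,\e>0$ there is a metric on $V$ of width $L$ for which all unit balls in $\ti V$ have volume less than $\e$.
\end{enumerate}
\end{theorem}

Flat bands $T^{n-1}\times[0,w]$ show that the dependence of \eqref{eq:band} on $R$ and on the width is optimal.

\begin{corollary}\label{cor:classes}
Inequality \eqref{eq:band} holds if $M$ is essential with torsion-free fundamental group, if $M$ is rationally essential, and if $M$ is width enlargeable.
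\end{corollary}

The second case contains Theorem \ref{thm:raede}, and the third settles the question left open in \cite{Rad19}. For a general essential manifold, a lower bound on the lengths of loops is needed only for loops of finite order.

\begin{theorem}\label{thm:torsion}
Let $n\geq 2$, let $(V,g)$ be a Riemannian band over an essential manifold $M^{n-1}$, and let $R>0$. Suppose that every loop representing a non-trivial element of finite order in $\pi_1(V)$ has length at least $R$. Then \eqref{eq:band} holds for some $p\in\ti V$.
\end{theorem}

Both inequalities come from the following statement. Guth's theorem provides a cover of small multiplicity and small diameter on a covering space. We show that this cover can be pulled back from the base. Recall that a cover has \emph{multiplicity} at most $n$ if no point lies in more than $n$ of its members.

\begin{theorem}\label{thm:width}
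Let $N$ be a closed Riemannian manifold of dimension $n\geq2$, let $q\colon X\to N$ be a connected regular Riemannian covering, and let $R>0$. Suppose that every $R$-ball in $X$ has volume at most $\delta_nR^n$. Then $N$ has a finite open cover $\{U_i\}$ of multiplicity at most $n$ such that any two points in the same component of $q^{-1}(U_i)$ are at distance less than $R$.
\end{theorem}

For closed manifolds we obtain a gap theorem, which extends \cite[Theorem 1.3]{BS21} to its exact range.

\begin{theorem}\label{thm:gap}
For a closed manifold $M$ of dimension $m\geq2$ the following are equivalent.
\begin{enumerate}[(a)]
\item $M$ is not properly essential.
\item For some metric on $M$, all unit balls in $\ti M$ have volume at most $\delta_m$.
\item For every $\e>0$ there is a metric on $M$ for which all unit balls in $\ti M$ have volume less than $\e$.
\end{enumerate}
\end{theorem}

We do not determine the optimal constants. Our $\delta_n$ has the same form $(cn)^{-n}$ as Nabutovsky's constant, with a smaller value of $1/c$, whereas $\omega_n$ has the form $(c\sqrt n)^{-n}$.

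The difficulty in Theorem \ref{thm:width} is that a ball may overlap very many of its translates, so that cutting and pasting inside it cannot be done equivariantly. Braun and Sauer get around this with an invariant measure on a Cantor set, and integration against this measure loses torsion classes. We instead map $X$ to a Hilbert space and move the image along the gradient of the logarithm of its Gaussian density. This flow is automatically equivariant. It makes the volume of the quotient arbitrarily small while keeping distant points apart, and then Guth's theorem can be applied to the quotient.

Section \ref{sec:large} contains the proof of Theorem \ref{thm:width}. The band width inequalities are derived in Section \ref{sec:main}, and the converse statements in Section \ref{sec:hom}.

\section{Largeness and equivariant width}\label{sec:large}

\subsection{Properly essential manifolds}

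A $\Gamma$-CW complex is \emph{proper} if its isotropy groups are finite. The space $\uE\Gamma$ is a proper $\Gamma$-CW complex in which every finite subgroup has a contractible fixed set. Every proper $\Gamma$-CW complex admits a $\Gamma$-map to $\uE\Gamma$, unique up to $\Gamma$-homotopy. The space $E\Gamma$ has the same universal property for free complexes. See \cite[Section 1]{Luc05}.

\begin{lemma}\label{lem:basic}
Let $M^m$ be a closed manifold with fundamental group $\Gamma$.
\begin{enumerate}[(a)]
\item If $M$ is essential and $\Gamma$ is torsion-free, or if $M$ is rationally essential, then $M$ is properly essential.
\item $M\times S^1$ is (properly) essential if and only if $M$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For torsion-free $\Gamma$ we have $\uE\Gamma=E\Gamma$. For any $\Gamma$, the module $\Q[\Gamma/H]$ is projective over $\Q\Gamma$ when $H$ is finite. Hence $C_*(\uE\Gamma;\Q)$ is a projective resolution of $\Q$, and $E\Gamma\to\uE\Gamma$ induces an isomorphism on $H_*^\Gamma(-;\Q)$.

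(b) Let $E$ be $E\Gamma$ or $\uE\Gamma$. The corresponding space for $\Gamma\times\Z$ is $E\times\R$. Its twisted chain complex is the tensor product of $\cO\otimes_{\Z\Gamma}C_*(E)$ with the cellular chain complex of $S^1$, which has zero differential. So
\[
H_{m+1}^{\Gamma\times\Z}(E\times\R;\cO)=H^\Gamma_{m+1}(E;\cO)\oplus H^\Gamma_m(E;\cO).
\]
The image of $[M\times S^1]$ lies in the second summand, where it equals the image of $[M]$.
\end{proof}

\begin{definition}
Let $q\colon\ti M\to M$ be the universal covering. A finite open cover $\{U_i\}$ of $M$ is \emph{$\pi_1$-finite} (respectively \emph{$\pi_1$-trivial}) if each component of each $q^{-1}(U_i)$ has finite (respectively trivial) stabilizer in $\pi_1(M)$.
\end{definition}

\begin{lemma}\label{lem:nerve}
A closed manifold $M^m$ with a $\pi_1$-finite cover of multiplicity at most $m$ is not properly essential. If the cover is $\pi_1$-trivial, then $M$ is not essential.
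\end{lemma}

\begin{proof}
Let $Y$ be the nerve of the cover of $\ti M$ by the components $W$ of the sets $q^{-1}(U_i)$, indexed by the pairs $(i,W)$. Then $\dim Y\leq m-1$. The vertices of a simplex have distinct labels $i$, so an element of $\Gamma=\pi_1(M)$ that preserves a simplex fixes it pointwise. Thus $Y$ is a proper (respectively free) $\Gamma$-CW complex.

Take a smooth partition of unity with $\supp\varphi_i\subset U_i$. Let $\varphi_{i,W}$ equal $\varphi_i\circ q$ on $W$ and $0$ elsewhere. These functions form a locally finite partition of unity and define a $\Gamma$-map $\ti M\to Y$. The map from $\ti M$ to $\uE\Gamma$ (respectively $E\Gamma$) factors through it up to $\Gamma$-homotopy, and $H_m^\Gamma(Y;\cO)=0$.
\end{proof}

\subsection{A map to Hilbert space}

For the rest of this section $q\colon X\to N$ is as in Theorem \ref{thm:width}, with deck group $\Gamma$ and distance $d$. After scaling we assume $R=1$.

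We consider real Hilbert spaces $\cH$ on which $\Gamma$ acts by linear isometries. An \emph{invariant projection} is an orthogonal projection commuting with $\Gamma$. An equivariant smooth immersion $F\colon X\to\cH$ induces a metric $g_F$ on $X$, which descends to $N$. We write $\vol_F$ for its volume measure and $\mu_F=F_*\vol_F$ for the resulting $\Gamma$-invariant measure on $\cH$. Put
\[
r_j=\frac{12^{-j}}{300}\qquad(j\geq0).
\]

Maps to $L^2(X)$ built from distance functions go back to \cite{Gro82,BCG95}. Working at a scale that depends on the point is in the spirit of Guth's good balls \cite{Gut11}. Indexing the scales by volume follows the measured descent of \cite{KLMN05}.

\begin{lemma}\label{lem:embed}
There are a Hilbert space $\cH$, invariant projections $P_0,\dots,P_J$, an equivariant map $\Phi\colon X\to\cH$ and an equivariant smooth immersion $F\colon X\to\cH$ with the following properties.
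\begin{enumerate}[(a)]
\item For every $x$ there is $j\leq J$ with $|P_j\Phi(x)|\geq14r_j$.
\item For all $x$ and $j$, the set $\{x':\langle P_j\Phi(x),P_j\Phi(x')\rangle\neq0\}$ has volume at most $\delta_n(300r_j)^n$.
\item If $d(x,x')\geq1$, then $\langle\Phi(x),\Phi(x')\rangle=0$.
\item $|F-\Phi|\leq r_{J+1}$ and $\vol_F\leq(2\sqrt n)^n\vol$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_j=\delta_n12^{-nj}=\delta_n(300r_j)^n$ and
\[
\rho_j(x)=\max\{\rho\in(0,1]:\vol B_\rho(x)\leq v_j\}.
\]
The function $\rho_j$ is $\Gamma$-invariant. It is $1$-Lipschitz because $B_{\rho-d(x,x')}(x')\subset B_\rho(x)$. By hypothesis $\rho_0=1$. Since $N$ is compact, there is $c>0$ with $\vol B_\rho(x)\geq c\rho^n$ for all $x$ and $\rho\leq1$. Hence $\rho_j\leq(\delta_n/c)^{1/n}12^{-j}$, and we can fix $J\geq0$ such that $\rho_{J+1}<6^{-J-1}$ everywhere.

For $0\leq j\leq J$ define $\psi_j,\Phi_j\colon X\to L^2(X)$ by
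\[
h_j(x,p)=\max\{\tfrac13\rho_j(x)-d(x,p),0\},\qquad
\psi_j(x)=v_j^{-1/2}h_j(x,\cdot)^n,\qquad
\Phi_j=2^{-j}|\psi_j|^{\frac1n-1}\psi_j .
\]
These maps are equivariant. The map $\psi_j$ is Lipschitz and nowhere zero, so $\Phi_j$ is Lipschitz as well. Choose a smooth embedding $\iota\colon N\to\R^D$ and let $\cH=L^2(X)^{J+1}\oplus\R^D$, with trivial action on $\R^D$. Let $P_j$ be the projection to the $j$-th copy of $L^2(X)$, and put $\Phi=(\Phi_0,\dots,\Phi_J,0)$.

(a) Let $j\geq 0$ be minimal with $\rho_{j+1}(x)<6^{-j-1}$. Then $j\leq J$ and $\rho_j(x)\geq6^{-j}$. The ball of radius $6^{-j-1}$ about $x$ has volume greater than $v_{j+1}=12^{-n}v_j$, and on it $h_j(x,\cdot)\geq6^{-j-1}$. Therefore
\[
|\Phi_j(x)|=2^{-j}|\psi_j(x)|^{1/n}\geq\frac{2^{-j}6^{-j-1}}{\sqrt{12}}\geq\frac{12^{-j}}{21}\geq14r_j .
\]

(b), (c) If $\langle\Phi_j(x),\Phi_j(x')\rangle\neq0$, then
\[
d(x,x')<\tfrac13\big(\rho_j(x)+\rho_j(x')\big)\leq\tfrac23\rho_j(x)+\tfrac13d(x,x').
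\]
So $d(x,x')<\rho_j(x)\leq1$, which gives both claims.

(d) The function $h_j$ is $\frac43$-Lipschitz in $x$, and $h_j(x,\cdot)$ is supported in a set of volume at most $v_j$. By the theorems of Rademacher and Fubini, for almost every $x$ the derivative of $\psi_j$ can be computed pointwise in $p$. H\"older's inequality then bounds its Hilbert--Schmidt norm:
\[
\|d\psi_j(x)\|_{HS}^2\leq\Big(\frac{4n}3\Big)^2\frac1{v_j}\int h_j^{2n-2}\,dp
\leq\Big(\frac{4n}3\Big)^2\Big(\frac1{v_j}\int h_j^{2n}\,dp\Big)^{1-\frac1n}
=\Big(\frac{4n}3\Big)^2|\psi_j(x)|^{2-\frac2n}.
\]
The derivative of $\xi\mapsto|\xi|^{1/n-1}\xi$ has operator norm at most $|\xi|^{1/n-1}$. Hence almost everywhere
\[
\|d\Phi\|_{HS}^2\leq\Big(\frac{4n}3\Big)^2\sum_{j\geq0}4^{-j}<3n^2 .
\]

Cover $N$ by finitely many evenly covered charts that are $(1+\vartheta)$-bi-Lipschitz, and let $\theta_\alpha$ be the lift to $X$ of a subordinate partition of unity. Convolving $\Phi$ with the same mollifier in all lifts of the $\alpha$-th chart gives a smooth equivariant map $\Phi^\alpha$ near $\supp\theta_\alpha$. Put $F=\sum_\alpha\theta_\alpha\Phi^\alpha+(0,\vartheta\,\iota\circ q)$. This is an equivariant smooth immersion, and
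\[
d\Big(\sum\theta_\alpha\Phi^\alpha\Big)=\sum\theta_\alpha\,d\Phi^\alpha+\sum d\theta_\alpha\otimes(\Phi^\alpha-\Phi).
\]
Choose first $\vartheta$ and then the radius of the mollifier small enough. By convexity of the Hilbert--Schmidt norm we get $\|dF\|_{HS}\leq2n$, and also $|F-\Phi|\leq r_{J+1}$. By the inequality of arithmetic and geometric means, the Jacobian of $F$ is at most $(\|dF\|_{HS}^2/n)^{n/2}\leq(2\sqrt n)^n$.
\end{proof}

\subsection{A volume decreasing flow}

Put
\[
\kappa_n=\tfrac1{16}(4\sqrt n)^{-n}=(2\sqrt n)^n300^n\delta_n .
\]
Let $P$ be an invariant projection of $\cH$, and let $a\geq0$ and $r>0$. We call an equivariant smooth immersion $F\colon X\to\cH$ \emph{$(P,a,r)$-thin} if
\[
\mu_F(B_r(y))\leq\kappa_nr^n\quad\text{for all }y\in\cH\text{ with }|Py|>a .
\]

The next lemma is the central step. It plays the role of Brakke's clearing out lemma for mean curvature flow \cite{Bra78}, and it uses the property of the Gaussian that underlies Huisken's monotonicity formula \cite{Hui90}. Our flow, however, is an ordinary differential equation and develops no singularities. Up to truncations, its velocity is the mean shift vector known in statistics \cite{FH75}.

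\begin{lemma}\label{lem:flow}
If $F$ is $(P,a,r)$-thin, then there is an equivariant smooth immersion $F'\colon X\to\cH$ such that
\begin{enumerate}[(a)]
\item $|F'-F|\leq r/2$ everywhere, and $F'=F$ on $\{|PF|\leq a\}$;
\item $\vol_{F'}\leq\vol_F$ everywhere, and $\vol_{F'}\leq2^{-n}\vol_F$ on $\{|PF|\geq a+2r\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Dividing $F$ and $a$ by $r$, we may assume $r=1$. Set
\[
\tau=\frac1{16\pi n},\qquad\beta=(4\pi\tau)^{-n/2}\kappa_n=2^{-n-4},\qquad\Omega=\{y\in\cH:|Py|>a\}.
\]
The time $t$ ranges over $(0,\tau]$. For an $n$-dimensional subspace $T\subset\cH$, let $\tr_TD^2$ denote the trace over $T$ of the spatial Hessian. We call a smooth function $h(y,t)$ a \emph{supersolution} if $\tr_TD^2h\leq\p_th$ for every such $T$.

\smallskip
\emph{Step 1: the Gaussian density.}
Choose a smooth non-increasing function $\chi$ that equals $1$ on $[0,\frac14]$ and $0$ on $[\frac34,\infty)$, with $|\chi'|\leq5$ and $|\chi''|\leq20$. Let
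\[
G(s,t)=(4\pi t)^{-n/2}e^{-s/4t},\qquad K(z,t)=\chi(|z|^2)\,G(|z|^2,t).
\]
Write $s=|z|^2$, and let $z_T$ be the projection of $z$ to $T$. Since $\p_tG=4sG_{ss}+2nG_s$, we have
\[
\tr_TD^2K-\p_tK=4(|z_T|^2-s)\chi G_{ss}+4|z_T|^2(\chi''G+2\chi'G_s)+2n\chi'G .
\]
The first and the last term are non-positive. The middle term vanishes unless $\frac14\leq s\leq\frac34$. In that range, since $t\leq\frac1{24}$, it is at most
\[
\Big(60+\frac{15}{2t}\Big)G\leq10\,t^{-1}(4\pi t)^{-n/2}e^{-1/(16t)}.
\]
The right hand side is increasing for $t\leq1/(8n+16)$, hence on $(0,\tau]$, and $10e^{-1/(16\tau)}=10e^{-\pi n}<1$. Thus
\[
\tr_TD^2K-\p_tK\leq\tau^{-1}(4\pi\tau)^{-n/2}.
\]

For $y\in\Omega$ define
\[
\Theta(y,t)=\int K(y-z,t)\,d\mu_F(z).
\]
The kernel vanishes for $|z|^2\geq\frac34$, and $\mu_F(B_1(y))\leq\kappa_n$. So we may differentiate under the integral. The function $\Theta$ is smooth and $\Gamma$-invariant, each of its derivatives is bounded when $t$ is bounded away from $0$, and
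\begin{equation}\label{eq:theta}
\Theta(y,\tau)\leq\beta,\qquad\tr_TD^2\Theta-\p_t\Theta\leq\beta/\tau .
\end{equation}

Let $d_F$ be the distance of $g_F$ on $X$. As $|F(x)-F(x')|\leq d_F(x,x')$, for $F(x)\in\Omega$ we have
\[
\Theta(F(x),t)\geq\int_{\{d_F(x,\cdot)<1/2\}}G\big(d_F(x,x')^2,t\big)\,d\vol_F(x').
\]
Since $g_F$ is lifted from a closed $n$-manifold, the right hand side tends to $1$ uniformly in $x$ as $t\to0$. Fix $t_0\in(0,\tau)$ such that
\begin{equation}\label{eq:start}
\Theta(F(x),t_0)\geq\tfrac12\quad\text{whenever }F(x)\in\Omega .
\end{equation}

\smallskip
\emph{Step 2: a global supersolution.}
On $\Omega$ the function $|Py|$ is smooth and convex, and its gradient has length one. Hence
\[
b(y,t)=\exp\big(4n(a+\tfrac12-|Py|)+16n^2t\big)
\]
satisfies $\tr_TD^2b\leq16n^2b=\p_tb$. Moreover $b\geq1$ for $|Py|\leq a+\frac12$, while $b\leq e^{-4n+n/\pi}\leq2\beta$ for $|Py|\geq a+\frac32$. By \eqref{eq:theta},
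\[
h=2\Theta+2\beta(1+t/\tau)+b
\]
is a supersolution on $\Omega$.

Choose a smooth concave non-decreasing function $f$ on $[0,\infty)$ with $f(s)=s$ on $[0,\frac12]$, which has a constant value $f_\infty\in[\frac12,1]$ on $[1,\infty)$. Put $u=f(h)$ on $\Omega$ and $u=f_\infty$ outside $\Omega$. Then $u=f_\infty$ on $\{|Py|\leq a+\frac12\}$, so $u$ is smooth on $\cH\times(0,\tau]$. It is $\Gamma$-invariant, and each of its derivatives is bounded for $t\geq t_0$. It has the following properties.
\begin{enumerate}[(1)]
\item $u$ is a supersolution, because $f'\geq0$ and $f''\leq0$.
\item $2\beta\leq u\leq f_\infty$, and $u(F(x),t_0)=f_\infty$ for all $x\in X$, by \eqref{eq:start}.
\item $u(y,\tau)\leq8\beta=2^{-n-1}$ for $|Py|\geq a+\frac32$, by \eqref{eq:theta} and $f(s)\leq s$.
\item $\p_t\log u\geq-n/(2t)$. Indeed, $t^{n/2}h$ is non-decreasing in $t$, and $sf'(s)\leq f(s)$.
\end{enumerate}

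\smallskip
\emph{Step 3: the flow.}
The vector field $Y=\nabla\log u$ is equivariant, and it is bounded with bounded derivatives on $\cH\times[t_0,\tau]$. It therefore generates equivariant diffeomorphisms $\Psi_t$ of $\cH$ with $\Psi_{t_0}=\mathrm{id}$. Put $F_t=\Psi_t\circ F$ and $F'=F_\tau$. Points outside $\Omega$ do not move.

Fix $x\in X$ and let $\ell(t)=\log\big(u(F_t(x),t)/2\beta\big)$. By (2) we have $0\leq\ell\leq(n+3)\log2\leq3n$. Along the trajectory of $x$,
\begin{equation}\label{eq:ell}
\ell'=\p_t\log u+|Y|^2 .
\end{equation}
By (4), $|Y|^2\leq\ell'+n/(2t)$. Integration by parts gives
\[
\int_{t_0}^\tau\sqrt t\,|Y|^2dt\leq\sqrt\tau\,\ell(\tau)+n\sqrt\tau\leq4n\sqrt\tau .
\]
By the Cauchy--Schwarz inequality,
\[
|F'(x)-F(x)|\leq\int_{t_0}^\tau|Y|\,dt\leq\big(2\sqrt\tau\cdot4n\sqrt\tau\big)^{1/2}=\frac1{\sqrt{2\pi}}<\frac12 .
\]
This proves (a).

Let $\Jac(t)$ be the density of $\vol_{F_t}$ with respect to $\vol_F$ at $x$, and let $T=dF_t(T_xX)$. The first variation formula, (1) and \eqref{eq:ell} yield
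\[
\frac d{dt}\log\Jac=\tr_TD^2\log u=\frac{\tr_TD^2u}u-|Y_T|^2\leq\p_t\log u\leq\ell' .
\]
Together with (2) this gives
\[
\Jac(\tau)\leq\frac{u(F'(x),\tau)}{f_\infty}\leq1 .
\]
If $|PF(x)|\geq a+2$, then $|PF'(x)|\geq a+\frac32$, and (3) gives $\Jac(\tau)\leq2^{-n}$. This proves (b).
\end{proof}

\begin{proposition}\label{prop:iterate}
If $F$ is $(P,a,r)$-thin and $\eta>0$, then there is an equivariant smooth immersion $F'\colon X\to\cH$ such that
\begin{enumerate}[(a)]
\item $|F'-F|\leq r$ everywhere, and $F'=F$ on $\{|PF|\leq a\}$;
\item $\vol_{F'}\leq\vol_F$ everywhere, and $\vol_{F'}\leq\eta\vol_F$ on $\{|PF|\geq a+7r\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $s_k=2^{-k}r$ and $a_k=a+6(r-s_k)$, so that $a_{k+1}=a_k+3s_k$. Put $F^0=F$. Suppose that $F^k$ is $(P,a_k,s_k)$-thin, and let $F^{k+1}$ be given by Lemma \ref{lem:flow}.

If $|Py|>a_{k+1}$ and $F^{k+1}(x)\in B_{s_{k+1}}(y)$, then $F^k(x)\in B_{s_k}(y)$, and so $|PF^k(x)|>a_k+2s_k$. Hence
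\[
\mu_{F^{k+1}}(B_{s_{k+1}}(y))\leq2^{-n}\mu_{F^k}(B_{s_k}(y))\leq\kappa_ns_{k+1}^n .
\]
Thus $F^{k+1}$ is $(P,a_{k+1},s_{k+1})$-thin, and the construction continues.

Every $F^k$ satisfies (a) and $\vol_{F^k}\leq\vol_F$. If $|PF(x)|\geq a+7r$, then $|PF^k(x)|\geq a+6r\geq a_k+2s_k$ for all $k$. At such a point each step multiplies the volume element by at most $2^{-n}$. Take $F'=F^k$ with $2^{-nk}\leq\eta$.
\end{proof}

\subsection{Equivariant width}

We use Guth's theorem only in the following qualitative form.

\begin{theorem}[{\cite[Theorem 0.1 and Lemma 0.8]{Gut17}}]\label{thm:guth}
For every $n$ and $\vartheta>0$ there is $v>0$ such that every closed Riemannian $n$-manifold of volume at most $v$ has a finite open cover of multiplicity at most $n$ by sets of diameter less than $\vartheta$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:width}]
Take $\Phi$ and $P_0,\dots,P_J$ from Lemma \ref{lem:embed}, and denote the immersion given there by $F_{J+1}$. Let $\eta>0$; its value will be fixed in Step 3.

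\smallskip
\emph{Step 1: removing the volume.}
We construct equivariant smooth immersions $F_J,F_{J-1},\dots,F_0$, in this order, with
\begin{equation}\label{eq:induct}
|F_j-\Phi|\leq2r_j,\qquad\vol_{F_j}\leq(2\sqrt n)^n\vol .
\end{equation}
Suppose that \eqref{eq:induct} holds for $F_{j+1}$, as it does for $j=J$. In particular $|F_{j+1}-\Phi|\leq r_j$.

We claim that $F_{j+1}$ is $(P_j,6r_j,r_j)$-thin. Let $|P_jy|>6r_j$, and suppose that $F_{j+1}$ maps both $x$ and $x'$ into $B_{r_j}(y)$. Then
\[
|P_j\Phi(x)|>4r_j>|P_j\Phi(x)-P_j\Phi(x')|,
\]
so $P_j\Phi(x)$ and $P_j\Phi(x')$ are not orthogonal. By Lemma \ref{lem:embed}(b),
\[
\mu_{F_{j+1}}(B_{r_j}(y))\leq(2\sqrt n)^n\delta_n(300r_j)^n=\kappa_nr_j^n,
\]
as claimed. Let $F_j$ be obtained from $F_{j+1}$ by Proposition \ref{prop:iterate}. It satisfies \eqref{eq:induct}.

Given $x$, choose $j$ as in Lemma \ref{lem:embed}(a). Then $|P_jF_{j+1}(x)|\geq13r_j$, so the step from $F_{j+1}$ to $F_j$ multiplies the volume element at $x$ by at most $\eta$. No other step increases it. Therefore
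\begin{equation}\label{eq:small}
\vol(N,g_{F_0})\leq\eta\,(2\sqrt n)^n\vol(N).
\end{equation}

\smallskip
\emph{Step 2: distant points stay apart.}
We claim that $|F_0(x)-\Phi(x)|\leq\frac25|\Phi(x)|$ for all $x$. If no step moves $x$, this follows from $|F_{J+1}(x)-\Phi(x)|\leq r_{J+1}$ and $|\Phi(x)|\geq14r_J$. Otherwise let $j$ be minimal with $F_j(x)\neq F_{j+1}(x)$. Then $|P_jF_{j+1}(x)|>6r_j$, so $|\Phi(x)|>5r_j$. Also $F_0(x)=F_j(x)$ lies within $2r_j$ of $\Phi(x)$, which proves the claim.

If $d(x,x')\geq1$, then $\Phi(x)$ and $\Phi(x')$ are orthogonal, and hence
\[
|F_0(x)-F_0(x')|\geq\Big(\frac1{\sqrt2}-\frac25\Big)\big(|\Phi(x)|+|\Phi(x')|\big)>2r_J .
\]
In other words,
\begin{equation}\label{eq:apart}
|F_0(x)-F_0(x')|\leq2r_J\quad\Longrightarrow\quad d(x,x')<1 .
\end{equation}
Note that $r_J$ does not depend on $\eta$.

\smallskip
\emph{Step 3: the cover.}
The number
\[
k=\max_{x\in X}\#\{\gamma\in\Gamma:d(x,\gamma x)<1\}
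\]
is finite, since $N$ is compact. Put $\vartheta=r_J/(2k)$. By \eqref{eq:small} and Theorem \ref{thm:guth}, we can choose $\eta$ so small that $(N,g_{F_0})$ has a finite open cover $\{U_i\}$ of multiplicity at most $n$ by sets of diameter less than $\vartheta$.

Let $W$ be a component of $q^{-1}(U_i)$ and let $x\in W$. By \eqref{eq:apart} it suffices to show that $|F_0-F_0(x)|<r_J$ on $W$. Suppose not. As $W$ is connected, there are points $x_0,\dots,x_k\in W$ with $|F_0(x_l)-F_0(x)|=2l\vartheta$.

Join $q(x_l)$ to $q(x)$ by a path of $g_{F_0}$-length less than $\vartheta$, and lift it starting at $x_l$. This gives $\gamma_l\in\Gamma$ with $|F_0(\gamma_lx)-F_0(x_l)|<\vartheta$. The numbers $|F_0(\gamma_lx)-F_0(x)|$ lie in the pairwise disjoint intervals $((2l-1)\vartheta,(2l+1)\vartheta)$, so the $\gamma_l$ are distinct. These numbers are also less than $2r_J$, so $d(x,\gamma_lx)<1$ for $l=0,\dots,k$ by \eqref{eq:apart}. This contradicts the definition of $k$.
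\end{proof}

\begin{remark}
The threshold $\kappa_n$ for the flow has the Euclidean form $(c\sqrt n)^{-n}$. The additional factor $n^{-n/2}$ in $\delta_n$ comes only from the Jacobian bound in Lemma \ref{lem:embed}(d). We do not know how to avoid it.
\end{remark}

\section{Proof of the band width inequalities}\label{sec:main}

As in \cite[Section 3]{Rad19} we pass to the double of the band. The linear dependence on the width comes from counting how many copies of $\ti V$ a ball in the universal cover of the double can meet.

\begin{proof}[Proof of Theorem \ref{thm:band}(i) and Theorem \ref{thm:torsion}]
Write $\Gamma=\pi_1(V)$ and $w=\wid(V,g)$. Suppose that every $R$-ball in $(\ti V,\ti g)$ has volume at most $\e_nR^{n-1}\min\{w,R\}$.

Using a normal collar, choose a metric $g'$ that is a product near $\p V$ and satisfies $g\leq g'\leq(6/5)^{2/n}g$. Passing from $g$ to $g'$ decreases no lengths, and it increases the volume of an $R$-ball by a factor of at most $6/5$. The double $N$ of $(V,g')$ is a closed Riemannian manifold diffeomorphic to $M\times S^1$.

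The universal cover $X$ of $N$ has deck group $\Gamma\times\Z$. It is a chain of copies $\ti V_k$, $k\in\Z$, of $(\ti V,\ti g')$, each the mirror image of its neighbours. The folding map $\phi\colon X\to\ti V$ is $\Gamma$-equivariant and preserves the lengths of paths. Its restriction to each $\ti V_k$ is an isometry of Riemannian manifolds.

Let $x\in\ti V_l$. A path from $x$ to $\ti V_k$, $k\neq l$, crosses $|k-l|-1$ copies from one side to the other. So $B_R(x)$ can meet $\ti V_k$ only if $|k-l|<1+R/w$. The number of such $k$ is at most
\[
3+\frac{2R}w\leq\frac{5R}{\min\{w,R\}}.
\]
Each set $B_R(x)\cap\ti V_k$ is mapped by $\phi$ into $B_R(\phi(x))$. Consequently
\[
\vol B_R(x)\leq\frac{5R}{\min\{w,R\}}\cdot\frac65\,\e_nR^{n-1}\min\{w,R\}=\delta_nR^n .
\]

Theorem \ref{thm:width} gives a finite open cover $\{U_i\}$ of $N$ of multiplicity at most $n$. The stabilizer of a component $W$ of the preimage of $U_i$ moves each point of $W$ by less than $R$. It is therefore finite, and the cover is $\pi_1$-finite. By Lemma \ref{lem:nerve}, $M\times S^1$ is not properly essential. By Lemma \ref{lem:basic}(b), neither is $M$. This proves Theorem \ref{thm:band}(i).

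Now assume the hypothesis on loops in Theorem \ref{thm:torsion}. An element of the finite stabilizer of $W$ has the form $(\gamma,0)$ with $\gamma\in\Gamma$ of finite order. For $x\in W$, the element $\gamma$ moves $\phi(x)$ by less than $R$, and so $\gamma=1$. Thus the cover is $\pi_1$-trivial, and the same two lemmas show that $M$ is not essential.
\end{proof}

The following manifolds satisfy the band width inequality, although they are covered neither by Theorem \ref{thm:raede} nor by \cite{BS21}.

\begin{example}
Let $m\geq4$. Let $B$ be the product of the Klein bottle with $T^{m-1}$, and let $\alpha$ be a circle in the Klein bottle representing the element of order two in its first homology. The torus $\alpha\times T^{m-1}$ represents a class of order two in $H_m(B;\Z)$. Oriented surgeries on $0$- and $1$-spheres turn it into a closed oriented manifold $M^m$ with a map $M\to B$ that represents the same class and is an isomorphism on fundamental groups.

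Since $B$ is aspherical and $\pi_1(B)$ is torsion-free, $M$ is properly essential. It is not rationally essential, and hence not filling enlargeable. It even has an inessential double cover, namely the one induced by $T^{m+1}\to B$, because $H_m(T^{m+1};\Z)$ has no torsion.
\end{example}

\section{The homological condition is necessary}\label{sec:hom}

We now show that a manifold which is not properly essential carries metrics with small balls. The two steps are obstruction theory and the degeneration of a metric along a map to a complex of lower dimension. Both are standard for the free classifying space, compare \cite{Bab92}, and we adapt them to $\uE\Gamma$.

\begin{proposition}\label{prop:obstruction}
If a closed manifold $M^m$, $m\geq1$, is not properly essential, then it has a $\pi_1$-finite cover of multiplicity at most $m$.
\end{proposition}

\begin{proof}
Let $\Gamma=\pi_1(M)$. If $\Gamma$ is finite, the cover $\{M\}$ will do. If $\Gamma$ is infinite and $m\leq2$, then $M$ is aspherical, so $\ti M=\uE\Gamma$ and $M$ is properly essential. We may therefore assume $m\geq3$.

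Let $E$ be the order complex of the poset of non-empty finite subsets of $\Gamma$. Its isotropy groups are finite. The fixed set of a finite subgroup is the order complex of a non-empty directed poset, and so it is contractible. Hence $E$ is a model for $\uE\Gamma$. Triangulate $M$ and let $c\colon\ti M\to E$ be a cellular $\Gamma$-map.

Since $E$ is contractible, its skeleton $E^{(m-1)}$ is $(m-2)$-connected, and in particular simply connected. The Hurewicz theorem and the cellular boundary map identify the $\Gamma$-module $\pi_{m-1}(E^{(m-1)})$ with
\[
A=C_m(E)/\p C_{m+1}(E).
\]
Consider the restriction $\ti M^{(m-1)}\to E^{(m-1)}$ of $c$. The obstruction to extending it equivariantly over the $m$-cells is the cocycle $\sigma\mapsto[c_\#\sigma]\in A$, see \cite[Section II.3]{tD87}.

By Poincar\'e duality, evaluation on the fundamental cycle is an isomorphism
\[
H^m(M;A)\longrightarrow\cO\otimes_{\Z\Gamma}A=\big(\cO\otimes_{\Z\Gamma}C_m(E)\big)\big/\p\big(\cO\otimes_{\Z\Gamma}C_{m+1}(E)\big).
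\]
It sends the obstruction class to $c_*[M]$, which is zero by hypothesis. So, after a modification on the $(m-1)$-cells, we obtain a $\Gamma$-map $c'\colon\ti M\to E^{(m-1)}$.

For a vertex $S$ of $E$, let $O_S\subset\ti M$ be the preimage under $c'$ of the open star of $S$. Every point lies in at most $m$ of these sets. Distinct subsets $S$ of the same cardinality are not adjacent in $E$, so the corresponding sets $O_S$ are disjoint. The open set $\bigcup_{|S|=i}O_S$ is $\Gamma$-invariant, and we let $U_i$ be its image in $M$. Each component of the preimage of $U_i$ lies in a single $O_S$, so its stabilizer preserves $S$ and is finite. Finitely many of the $U_i$ cover $M$.
\end{proof}

\begin{proposition}\label{prop:collapse}
Suppose that a closed manifold $M^m$ has a $\pi_1$-finite cover of multiplicity at most $m$. Then for every $\e>0$ there is a metric on $M$ for which all unit balls in $\ti M$ have volume less than $\e$.
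\end{proposition}

\begin{proof}
Let $\varphi_i$ and $\varphi_{i,W}$ be as in the proof of Lemma \ref{lem:nerve}. Fix a metric $g_0$ on $M$ and put
\[
g_\vartheta=m^2\sum_id\varphi_i^2+\vartheta g_0\qquad(\vartheta>0).
\]
At each point at most $m$ of the differentials $d\varphi_i$ are non-zero, and their sum vanishes. So the first summand has rank at most $m-1$, and $\vol(M,g_\vartheta)\to0$ as $\vartheta\to0$.

The compact set $\supp\varphi_i$ meets only finitely many components of $U_i$. Hence the stabilizers of those $W$ with $\varphi_{i,W}\not\equiv0$ have order at most some $k$, independent of $\vartheta$. Each such $W$ covers its image in $M$ with at most $k$ sheets.

Given $x\in\ti M$, choose $(i,W)$ with $\varphi_{i,W}(x)\geq1/m$. This function is $\frac1m$-Lipschitz for $\ti g_\vartheta$, so it is positive on $B_1(x)$. Thus $B_1(x)\subset W$, and $\vol B_1(x)\leq k\vol(M,g_\vartheta)$. This is less than $\e$ for small $\vartheta$.
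\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:band}(ii)]
By Propositions \ref{prop:obstruction} and \ref{prop:collapse}, $M$ has a metric $g_M$ for which all unit balls in $\ti M$ have volume less than $\e/2$. The metric $g_M+L^2dt^2$ on $V$ has width $L$. Each unit ball in its universal cover lies in the product of a unit ball in $\ti M$ with an interval of length at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Propositions \ref{prop:obstruction} and \ref{prop:collapse} show that (a) implies (c), and (c) clearly implies (b). If (b) holds, then Theorem \ref{thm:width}, applied to the universal covering, gives a $\pi_1$-finite cover of multiplicity at most $m$. Now (a) follows from Lemma \ref{lem:nerve}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classes}]
In the first two cases $M$ is properly essential by Lemma \ref{lem:basic}(a). If $M$ is width enlargeable, then for every metric the universal cover contains a unit ball whose volume is at least a positive dimensional constant \cite[Proposition 2.29]{Rad19}. By Propositions \ref{prop:obstruction} and \ref{prop:collapse}, $M$ is again properly essential.
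\end{proof}

\begin{remark}
By Theorem \ref{thm:gap} and Lemma \ref{lem:basic}(b), a closed manifold $M$ of dimension at least two has metrics with arbitrarily small unit balls in the universal cover if and only if $M\times S^1$ does. Moreover, Theorem \ref{thm:band} then says that the band width inequality holds for $M$ precisely when $M$ has no such metrics. This is the macroscopic form, with a non-sharp constant, of Gromov's conjecture recalled in the introduction.
\end{remark}

\end{document}
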